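\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{assumption}{Assumption}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}

\title{Stochastic Evolution Equations with Accretive Drift in Banach Spaces: A Stochastic Crandall--Liggett Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equation $dX+AX\,dt\ni F(X)\,dt+G(X)\,dW$ is studied for a nonlinear, possibly multivalued, $m$-accretive operator $A$ in a $2$-smooth Banach space, with Lipschitz $F$ and $G$. The implicit Euler scheme is shown to converge, uniformly in time and in mean square, to a unique mild solution, provided that $A$ is densely defined or the space is uniformly convex. This covers every $m$-accretive operator in $L^p$, $2\le p<\infty$, with no coercivity, compactness or semilinear structure. The solution obeys a maximal estimate whose constant does not depend on $A$, and such an estimate is shown to fail in every Banach space that is not $2$-smooth. The maximal estimates adapt a smooth gauge used by Tang and Zhou for Hamilton--Jacobi--Bellman equations.
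\end{abstract}

\section{Introduction}

Let $E$ be a real separable Banach space. Let $W$ be a cylindrical Wiener process over a separable Hilbert space $\Xi$, on a filtered probability space satisfying the usual conditions. Let $A\subset E\times E$ be \emph{$m$-accretive}: for each $\lambda>0$, the resolvent $J_\lambda:=(I+\lambda A)^{-1}$ is a nonexpansive map defined on all of $E$. The closure of the domain $D(A)$ is denoted by $\D$. On a fixed interval $[0,T]$ we consider
\begin{equation}\label{see}
dX(t)+AX(t)\,dt\ni F(t,X(t))\,dt+G(t,X(t))\,dW(t),\qquad X(0)=\zeta\in\D .
\end{equation}
Here $F$ and $G$ are Lipschitz in the state, with values in $E$ and in the space $\gamma(\Xi,E)$ of $\gamma$-radonifying operators. For a partition $\pi=\{0=t_0<\dots<t_\nu=T\}$ with steps $h_k:=t_k-t_{k-1}$ and mesh $|\pi|$, the implicit Euler scheme is
\begin{equation}\label{euler}
x_0=\zeta,\qquad x_k=J_{h_k}\Big(x_{k-1}+\int_{t_{k-1}}^{t_k}F(t,x_{k-1})\,dt+\int_{t_{k-1}}^{t_k}G(t,x_{k-1})\,dW(t)\Big).
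\end{equation}

When $G=0$, the scheme converges by the theorem of Crandall and Liggett \cite{CL} and its extensions \cite{Ben,CE,Kob}. Nothing is required of $A$ beyond $m$-accretivity, and the limit serves as the definition of the solution. We ask whether this remains true when $G\neq0$. The deterministic estimates give no answer, since they involve the total variation of the forcing.

For linear $A$, the question concerns stochastic convolutions with a contraction semigroup. It was settled by Kotelenez \cite{Kot} in Hilbert spaces and by van Neerven and Zhu \cite{NZ} in $2$-smooth Banach spaces. Van Neerven and Veraar \cite{NV} proved uniform convergence of time discretizations in the latter setting. Semilinear equations in Banach spaces are treated by subtracting the stochastic convolution; see Da Prato and Zabczyk \cite{DZ} and Marinelli \cite{Mar}.

For a nonlinear principal part, the abstract theory concerns operators that are monotone for an inner product. The variational approach of Krylov and Rozovskii \cite{KR} requires coercivity and growth conditions. Multivalued operators are studied by C\'epa \cite{Cep}, R\u{a}\c{s}canu \cite{Ras} and Gess and T\"olle \cite{GT}, and more recently by Fan, Hong and Liu \cite{FHL} and by Garrido, P\'erez-Aros and Staudigl \cite{GPS}. The closest of these to our aim is \cite{Ras}. When two solutions in a Hilbert space are driven by different paths, the difference of the paths is paired linearly with the accumulated drift, and a bound on the variation of the drift controls this pairing. In a Banach space the same difference sits inside the nonlinear duality map, and the argument breaks down. We know of no existence theorem for general nonlinear $m$-accretive operators in $L^p$, $p>2$, even with a single additive Brownian motion.

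We prove the following.
\begin{itemize}
\item Let $E$ be $2$-smooth, and let $D(A)$ be dense or $E$ be uniformly convex. Then \eqref{see} has a unique mild solution, and \eqref{euler} converges to it along every sequence of partitions with vanishing mesh (Theorem \ref{main}).
\item Every strong solution is the mild solution. If the affine hull of $D(A)$ is dense, the mild solution is stable under resolvent convergence, and is thus the limit of the Yosida approximations (Theorems \ref{cons} and \ref{stab}).
\item The solution satisfies a maximal estimate that is uniform in $A$. No such estimate holds unless $E$ is $2$-smooth (Theorem \ref{nec}).
\end{itemize}
Thus, for densely defined operators, the Crandall--Liggett theorem has a stochastic version with a uniform estimate exactly in the $2$-smooth spaces.

Our maximal estimates draw on the work of Tang and Zhou \cite{TZ} on viscosity solutions; see also \cite{TZ2}. They compare the state with a centre transported by the semigroup, so that the unbounded operator drops out of It\^o's formula. They measure the distance by a smooth functional $\Upsilon$ equivalent to a power of the supremum norm, which goes back to Zhou \cite{Zhou}. Our proof has three ingredients.

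(a) We carry $\Upsilon$ over to $2$-smooth spaces and to discrete time. Its It\^o inequality holds path by path. It therefore gives maximal estimates also when the forcing is not a martingale.

(b) We compare the scheme with the one driven by a moving average of the noise, to which the deterministic theory applies. The operator $A$ disappears from the distance between the two schemes. The difference of the two driving paths is a stationary Gaussian process, so its contribution cancels by symmetry. What remains measures how far the linearized scheme is from the identity over short times. Malliavin derivatives play a comparable role in the work of Karlsen and Storr\o{}sten \cite{KS} on the doubling of variables for stochastic conservation laws, which follows Feng and Nualart \cite{FN}.

(c) We show that the linearized scheme is close to the identity on average. The distance from a slowly moving centre $z$ dissipates only a bounded amount in total; this is B\'enilan's inequality \cite{Ben} with noise. Hence a small random dilation about $z$ passes through the scheme with almost no loss of norm, and convexity of the norm forces it to keep its direction too. The difference of two dilations is a translation, which gives the claim.

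Our results have two limits. We do not treat operators with non-dense domain in spaces that are not uniformly convex. Also, solutions are defined by approximation, as in \cite{CL}, and we do not characterize them by integral inequalities.

Section 2 collects the facts we use. Section 3 introduces the gauge and the maximal estimates. Section 4 compares the scheme with its mollified version and is the core of the paper. Section 5 proves existence and uniqueness. Section 6 contains consistency, stability and examples, and Section 7 shows that $2$-smoothness is necessary.

\section{Preliminaries}

\subsection{Smooth Banach spaces}

Put $N(x):=\frac12\|x\|^2$. The space $E$ is \emph{$2$-smooth} if, for some constant $c$,
\[
\|u+y\|+\|u-y\|\le 2+c\|y\|^2\qquad\text{whenever }\|u\|=1 .
\]
Equivalently, $N$ is Fr\'echet differentiable and $j:=N'$ is Lipschitz, with a constant $K\ge1$; see \cite[Section IV.5]{DGZ} and \cite{NZ}. Then $E$ is reflexive, $\|j(x)\|=\|x\|$, $\langle j(x),x\rangle=\|x\|^2$, and
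\begin{equation}\label{taylor}
N(x+y)\le N(x)+\langle j(x),y\rangle+\tfrac K2\|y\|^2 .
\end{equation}
Progressive integrands $g\in L^2(\Omega\times[0,T];\gamma(\Xi,E))$ have an It\^o integral \cite{Ond}, and
\[
\EE\Big\|\int g\,dW\Big\|^2\le C_K\,\EE\int\|g\|_\gamma^2\,dt .
\]
The following assumption is in force until Section 7.

\begin{assumption}\label{A1}
The space $E$ is $2$-smooth and $A$ is $m$-accretive. Moreover, $D(A)$ is dense or $E$ is uniformly convex.
\end{assumption}

Hilbert spaces, the spaces $L^p$ with $2\le p<\infty$, and their closed subspaces are $2$-smooth and uniformly convex.

A unit vector $e$ is \emph{strongly exposed} if $\|p_n\|\to1$ and $\langle j(e),p_n\rangle\to1$ imply $p_n\to e$. Since $E$ is reflexive, its unit ball is the closed convex hull of such vectors \cite[Chapter 5]{BL}. Define
\[
\Gamma(p,y):=N(p)+N(y)-\langle j(y),p\rangle\ \ge\ \tfrac12(\|p\|-\|y\|)^2 .
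\]
This function is homogeneous of degree two, and it is Lipschitz on the ball of radius $R$ with constant $C_KR$.

\begin{lemma}\label{breg}
Let $(y_n)$ be bounded and $\Gamma(p_n,y_n)\to0$. Then $p_n-y_n\to0$ if $E$ is uniformly convex, and also if all $y_n$ equal one strongly exposed vector.
\end{lemma}

\begin{proof}
We have $\|p_n\|-\|y_n\|\to0$ and $\langle j(y_n),p_n\rangle-\|y_n\|^2\to0$. This settles the second case. In the first case, pass to a subsequence with $\|y_n\|\to a$. If $a>0$, then $\|p_n+y_n\|\to2a$ and uniform convexity applies. If $a=0$, both sequences tend to zero.
\end{proof}

\subsection{Accretive operators and implicit schemes}

We recall three standard properties \cite[Chapter 3]{Bar}. If $y\in Ax$ and $y'\in Ax'$, then $\langle j(x-x'),y-y'\rangle\ge0$. If $y\in Az$, then $\|J_hz-z\|\le h\|y\|$. Finally, $J_\lambda z\to z$ as $\lambda\to0$ for $z\in\D$.

For $m$-accretive operators $A_n$ with resolvents $J^n_\lambda$, we write $A_n\to A$ if $J_\lambda^nx\to J_\lambda x$ for all $\lambda>0$ and $x\in E$. In that case, for every $z\in\D$ and $\rho>0$ there are $M_\rho$ and points $z_n$ such that, for large $n$,
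\begin{equation}\label{slow}
\|z_n-z\|\le\rho,\qquad \|J_h^nz_n-z_n\|\le M_\rho h\quad(h>0).
\end{equation}
Indeed, take $z_n=J_\lambda^nz$ with $\|J_\lambda z-z\|<\rho$, and note that $(z-z_n)/\lambda\in A_nz_n$.

The \emph{$(A,\pi)$-scheme with increments $\Delta_k$} is the sequence $x_k=J_{h_k}(x_{k-1}+\Delta_k)$. We identify it with the step function equal to $x_k$ on $[t_k,t_{k+1})$. A scheme started from $x$ at a time $s\in\pi$ is set equal to $x$ on $[0,s]$. Changing the initial point and the increments changes a scheme by at most the sum of the norms of the changes.

\begin{theorem}[\cite{CL,CE,Kob}; see {\cite[Section 4.1]{Bar}}]\label{CL}
Let $A$ be $m$-accretive in an arbitrary Banach space, let $x\in\D$, and let $\phi$ be continuous on $[0,T]$. As $|\pi|\to0$, the $(A,\pi)$-schemes from $x$ with increments $\int_{t_{k-1}}^{t_k}\phi\,dt$ converge uniformly to a continuous $\D$-valued function.
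\end{theorem}

\begin{lemma}\label{det}
Let $A_n\to A$, $|\pi_n|\to0$, $s_n\in\pi_n$ and $s_n\to s$. For $x$ and $\phi$ as above, the $(A_n,\pi_n)$-schemes started from $x$ at time $s_n$ converge uniformly to a continuous $\D$-valued function.
\end{lemma}

\begin{proof}
Prolong $\phi$ and the partitions beyond $T$ and shift time by $s_n$. Since $\phi(s_n+\cdot)\to\phi(s+\cdot)$ in $L^1$, we may assume $s_n=0$. By density we may also assume $x=J_1y$, and then replace $x$ by $x^n:=J_1^ny$.

We use the space $c(E)$ of convergent sequences, as in Goldstein \cite{Gol}. The operator $\mathbf A$ acting coordinatewise by $(A_n)$ is $m$-accretive in $c(E)$, and $(x^n)\in D(\mathbf A)$. By Theorem \ref{CL}, the $(\mathbf A,\pi_n)$-schemes converge uniformly to a continuous function $(u_r)_{r\ge1}$ with values in $c(E)$. The $n$-th coordinate of the $n$-th scheme is the scheme in the statement. The range of $(u_r)$ is compact, so $u_r$ converges uniformly to some $u$. Passing to the limit in the coordinate turns $\mathbf A$-schemes into $A$-schemes. Hence $u$ is $\D$-valued.
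\end{proof}

The next lemma reduces the problem to the affine hull of the domain. Its argument comes from the theory of nonexpansive retractions; see Bruck \cite{Bru}.

\begin{lemma}\label{proj}
Let $E$ be uniformly convex. After moving the origin to a suitable point of $\D$, there is a linear contractive projection $P$ onto $Y:=\overline{\operatorname{span}}\,\D$ such that $J_\lambda P=J_\lambda$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Let $x$ be the midpoint of $a,b\in\D$. Then $\limsup_{\lambda\to0}\|J_\lambda x-a\|\le\|x-a\|$, and likewise for $b$. Uniform convexity gives $J_\lambda x\to x$. Hence $\D$ is convex.

Take a dense sequence $(z_i)$ in $\D$ and weights $\alpha_i>0$ with $\sum\alpha_i=1$ and $\sum\alpha_i\|z_i\|<\infty$. Move the origin to $\sum\alpha_iz_i$. Then $-\alpha_iz_i=\sum_{l\ne i}\alpha_lz_l\in\D$, so the convex cone $\bigcup_nn\D$ is dense in $Y$. Taking weak limits along a free ultrafilter, put $Qx:=\lim_nJ_{1/n}x$ and $Px:=\lim_nnQ(x/n)$. These are nonexpansive retractions onto $\D$ and $Y$, respectively.

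For $u\in Y$ we have $\|su-Px\|\le\|su-x\|$. Letting $s\to\pm\infty$ gives
\[
\langle j(u),x-Px\rangle=0,\qquad u\in Y .
\]
This property determines $Px\in Y$ uniquely and is linear in $(x,Px)$, so $P$ is linear. For $u=J_\lambda x-J_\lambda Px$, accretivity gives $\|u\|^2\le\langle j(u),x-Px\rangle=0$.
\end{proof}

\subsection{Gaussian calculus}

Let $(w_t)_{t\in\R}$ be a finite-dimensional Brownian motion. For $\kappa\in L^2(\R)$ write $w(\kappa):=\int\kappa\,dw$, and let $(\cdot,\cdot)$ be the inner product of $L^2(\R)$. We shall meet random variables
\[
Y=\Phi(w(\kappa_1),\dots,w(\kappa_r)),
\]
where the $\kappa_i$ are linearly independent, $\Phi$ takes values in a reflexive space, and the Lipschitz constant of $\Phi$ on a ball grows at most exponentially with the radius. By Rademacher's theorem \cite[Chapter 6]{BL}, $\Phi$ is differentiable almost everywhere. For a vector $v$, put
\[
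\partial_{\kappa v}Y:=\sum_i(\kappa,\kappa_i)\,\partial_i\Phi[v].
\]
This is the derivative of $Y$ when $dw$ is shifted in the direction $\kappa v\,ds$. Gaussian integration by parts reads
\begin{equation}\label{ibp}
\EE\big[Y\;v\cdot w(\kappa)\big]=\EE\,\partial_{\kappa v}Y .
\end{equation}
We also use Pisier's inequality \cite[Theorem 2.2]{Pis}. For independent standard Gaussian vectors $\gamma,\gamma'$ and $1\le q<\infty$,
\begin{equation}\label{pis}
\|\Phi(\gamma)-\EE\Phi(\gamma)\|_{L^q}\le\tfrac\pi2\|\Phi'(\gamma)\gamma'\|_{L^q}.
\end{equation}
It follows by differentiating $\Phi(\gamma\cos\theta+\gamma'\sin\theta)$ in $\theta$. If $\Phi$ is real-valued and $L$-Lipschitz, the right side is at most $C_qL$.

\section{A smooth gauge functional and maximal estimates}

For $x\in E$ and $r>0$ define
\[
\Upsilon(x,r):=r^{-4}\big(r^2-\|x\|^2\big)_+^3+3\|x\|^2,\qquad \Upsilon(x,0):=3\|x\|^2 .
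\]
When $r$ is the running maximum of a path with current value $x$, this is the functional $\Upsilon^{1,3}$ of \cite{TZ}.

\begin{lemma}[It\^o inequality]\label{ito}
The gradient $\partial_x\Upsilon$ is $18K$-Lipschitz for the distance $\|x-x'\|+|r-r'|$, and $\|\partial_x\Upsilon(x,r)\|\le6\|x\|$. Suppose that $\|y_k\|\le\|y_{k-1}+\Delta_k\|$ for all $k$. Put $y_k^*:=\max_{i\le k}\|y_i\|$ and $p_k:=\partial_x\Upsilon(y_k,y_k^*)$. Then
\begin{equation}\label{itoineq}
(y_k^*)^2\le3\|y_0\|^2+\sum_{i=1}^k\big(\langle p_{i-1},\Delta_i\rangle+9K\|\Delta_i\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_x\Upsilon=6\,\theta(\|x\|/r)\,j(x)$, where $\theta(a):=1-(1-a^2)_+^2$ and $\theta(\infty):=1$. Here $0\le\theta\le1$, $|\theta'|\le2$, and $\theta'=0$ on $[1,\infty)$. So the Lipschitz constants of $\partial_x\Upsilon$ in $x$ and in $r$ are at most $6(K+2)$ and $12$.

Since $\theta\ge0$, the gauge is nondecreasing in $\|x\|$. Hence $\Upsilon(x,r)\ge r^2$. Also $\Upsilon(x,r)=\Upsilon(x,r\vee\|x\|)$. Therefore
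\begin{align*}
\Upsilon(y_k,y_k^*)=\Upsilon(y_k,y_{k-1}^*)&\le\Upsilon(y_{k-1}+\Delta_k,y_{k-1}^*)\\
&\le\Upsilon(y_{k-1},y_{k-1}^*)+\langle p_{k-1},\Delta_k\rangle+9K\|\Delta_k\|^2 .
\end{align*}
Summing over $k$ gives \eqref{itoineq}.
\end{proof}

By \emph{data} we mean a triple $(\zeta,f,g)$, where $\zeta\in L^2(\Omega,\mathcal F_0;E)$ and $f$, $g$ are square integrable progressive processes in $E$ and $\gamma(\Xi,E)$. The scheme with these data starts from $\zeta$ and has increments $\int_{t_{k-1}}^{t_k}f\,dt+\int_{t_{k-1}}^{t_k}g\,dW$.

\begin{lemma}\label{mart}
Let $X$ and $\tilde X$ be the $(A,\pi)$-schemes with data $(\zeta,f,g)$ and $(\tilde\zeta,\tilde f,\tilde g)$. With $C$ depending only on $K$ and $T$, for all $t\le T$,
\begin{equation}\label{maxest}
\EE\sup_{s\le t}\|X(s)-\tilde X(s)\|^2\le C\,\EE\Big[\|\zeta-\tilde\zeta\|^2+\int_0^t\big(\|f-\tilde f\|^2+\|g-\tilde g\|_\gamma^2\big)\,ds\Big].
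\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{itoineq} to $y_k=x_k-\tilde x_k$ and take expectations. The terms $\langle p_{i-1},\int(g-\tilde g)\,dW\rangle$ have mean zero. The terms $\langle p_{i-1},\int(f-\tilde f)\,ds\rangle$ sum to at most
\[
\tfrac12(y_k^*)^2+18T\int_0^{t_k}\|f-\tilde f\|^2\,ds .
\]
The quadratic terms are bounded by the right side of \eqref{maxest}.
\end{proof}

The second estimate allows correlated increments. Let $w$ take values in $\R^m$, with standard basis $(e_a)$. For a linear map $B:\R^m\to E$ put $|B|:=\sum_a\|Be_a\|$. We call linearly independent functions $\kappa_1,\dots,\kappa_\nu$ \emph{kernels} if
\begin{equation}\label{ker}
\kappa_k\ge0,\qquad\int\kappa_k=h_k,\qquad\sum_k\kappa_k\le1 .
\end{equation}
Each coordinate of $w(\kappa_k)$ then has variance at most $h_k$, and $\sum_i|(\kappa,\kappa_i)|\le\|\kappa\|_{L^1}$ for every $\kappa$.

\begin{lemma}\label{gauss}
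Let $S_k:E\to E$ be nonexpansive maps, let $\kappa_k$ be kernels, and put $\xi_k:=w(\kappa_k)$ and $\tau:=\sum h_k$. Let
\[
x_k=S_k(x_{k-1}+B_k\xi_k),\qquad\tilde x_k=S_k(\tilde x_{k-1}+\tilde B_k\xi_k),\qquad x_0=\tilde x_0\in E .
\]
Put $b:=\max|B_k-\tilde B_k|$, $b':=\max|B_k|+\max|\tilde B_k|$ and $y^*:=\max\|x_k-\tilde x_k\|$. Then
\[
\EE(y^*)^2\le45K\,bb'\tau,\qquad\|y^*\|_{L^q}\le C_{K,q}\,b'\sqrt\tau\quad(q<\infty).
\]
\end{lemma}

\begin{proof}
Use \eqref{itoineq} with $y_k=x_k-\tilde x_k$ and $\Delta_k=(B_k-\tilde B_k)\xi_k$. Shifting $dw$ by $\lambda\kappa_ke_a\,ds$ changes every $y_i$, and hence every $y_i^*$, by at most $|\lambda|b'h_k$. So $\|\partial_{\kappa_ke_a}p_{k-1}\|\le36Kb'h_k$, and \eqref{ibp} gives
\[
\EE\langle p_{k-1},\Delta_k\rangle\le36Kbb'h_k .
\]
Since $\EE\|\Delta_k\|^2\le b^2h_k$, the first bound follows.

A shift by $\phi\,ds$, with $\phi\in L^2(\R;\R^m)$, changes $y^*$ by at most $b'\int(\sum\kappa_k)|\phi|\le b'\sqrt\tau\,\|\phi\|_{L^2}$. The second bound now follows from the first and \eqref{pis}.
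\end{proof}

\section{Implicit schemes with mollified noise}

We write $\Lim$ for $\limsup_{\delta\to0}\limsup_{n\to\infty}$.

\begin{theorem}\label{key}
Suppose that the affine hull of $D(A)$ is dense. Let $A_n\to A$ and $|\pi_n|\to0$, let $(x^n)$ be bounded in $E$, and let $B:\R^m\to E$ be linear. Let $X^n$ and $X^{n,\delta}$ be the $(A_n,\pi_n)$-schemes from $x^n$ with increments
\[
B(w_{t_k}-w_{t_{k-1}})\qquad\text{and}\qquad\int_{t_{k-1}}^{t_k}B\,\frac{w_t-w_{t-\delta}}{\delta}\,dt ,
\]
respectively. Then $\Lim\EE\sup_{t\le T}\|X^n(t)-X^{n,\delta}(t)\|=0$.
\end{theorem}

\begin{proof}
We drop the index $n$, write $S_k:=J^n_{h_k}$, and assume $|\pi|\le\delta\le1$. Put $c_0(r):=\mathbf 1_{\{r\ge0\}}$ and $c_\delta(r):=\min(1,r_+/\delta)$, and define
\[
\kappa_k^0(s):=c_0(t_k-s)-c_0(t_{k-1}-s),\qquad\kappa_k^\delta(s):=c_\delta(t_k-s)-c_\delta(t_{k-1}-s).
\]
The two sequences of increments are $Bw(\kappa_k^0)$ and $Bw(\kappa_k^\delta)$. Both families satisfy \eqref{ker}. Each is linearly independent, since $\kappa_k$ is positive on $(t_{k-1},t_k)$, where the earlier functions vanish. Moreover,
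\begin{equation}\label{supp}
\kappa_k^\delta\le\frac{h_k}{\delta}\,\mathbf 1_{[t_{k-1}-\delta,\,t_k]},\qquad\|\kappa_k^\delta\|_{L^2}\le h_k\delta^{-1/2}.
\end{equation}

\medskip
\emph{Step 1. Reductions.}
Translate $A_n$ by $J_1^n0$ and $A$ by $J_10$. We may then assume that
\[
0\in\D,\qquad\|S_k0\|\le Ch_k .
\]
If $D(A)$ is dense, let $\mathcal E$ be the set of strongly exposed vectors. Otherwise let $\mathcal E:=\D$. In both cases $\mathcal E$ has dense linear span.

Choose a space $V$ spanned by finitely many elements of $\mathcal E$ and nearly containing the vectors $Be_a$. Replace these vectors by nearby points of $V$. Then append small multiples of the spanning elements, driven by additional Brownian motions. This changes $B$ arbitrarily little in the norm $|\cdot|$. By Lemma \ref{gauss}, both schemes change arbitrarily little, uniformly in $n$ and $\delta$. So we may assume that $B$ maps $\R^m$ \emph{onto} $V$.

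\medskip
\emph{Step 2. Schemes with a random dilation.}
Let $\beta$ be a real Brownian motion independent of $w$. For either family $(\kappa_k)$ and for $\eps\in[0,1]$, put $\vartheta_k:=\beta(\kappa_k)$ and $\xi_k:=w(\kappa_k)$, and consider
\begin{equation}\label{dil}
x_0=x^n,\qquad x_k=S_k\big(e^{\eps\vartheta_k}x_{k-1}+B\xi_k\big).
\end{equation}
For $\eps=0$ these are the schemes of the theorem. The letter $\Theta$ denotes nonnegative random variables whose moments of every order are bounded uniformly in $n$, $\delta$, $\eps$ and all indices. It may change from line to line.

Let $\Lambda_k:=\exp(\eps\sum_{i\le k}\vartheta_i)$. The sums $\sum_{i\le k}\vartheta_i$ are bounded by the oscillation of $\beta$ on $[-1,T]$, so $\max_k\Lambda_k^{\pm1}\le\Theta$. Given $\beta$, the sequence $x_k/\Lambda_k$ is of the type in Lemma \ref{gauss}, with the nonexpansive maps $\Lambda_k^{-1}S_k(\Lambda_k\,\cdot)$ and with $B_k=B/\Lambda_k$. We compare it with the sequence for $\tilde B_k=0$, which is bounded by $\|x^n\|+CT\max\Lambda_k^{-1}$. This gives
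\begin{equation}\label{mom}
\max_k\|x_k\|\le\Theta .
\end{equation}

Let $\partial_ix_k[v]$ be the derivative of $x_k$ with respect to $(\vartheta_i,\xi_i)$ in the direction $v=(v^0,v')\in\R\times\R^m$. The variable $x_k$ depends on this pair only through $e^{\eps\vartheta_i}x_{i-1}+B\xi_i$, and with Lipschitz constant $\Lambda_k/\Lambda_i$. Hence
\begin{equation}\label{der}
\|\partial_ix_k[v]\|\le\frac{\Lambda_k}{\Lambda_i}\,\big\|\eps v^0e^{\eps\vartheta_i}x_{i-1}+Bv'\big\|,\qquad
\|\partial_{\kappa v}x_k\|\le\Theta\,|v|\,\|\kappa\|_{L^1},
\end{equation}
where $\partial_{\kappa v}$ now refers to the Brownian motion $(\beta,w)$. In particular, there is a random linear map $L_{ki}:V\to E$ such that
\[
L_{ki}Bv'=\partial_ix_k[(0,v')],\qquad\|L_{ki}\|\le\Theta .
\]

We shall average over short time windows. For $k<\nu$ with $t_k\ge\delta$, let $l=l(k)$ be the largest index with $t_l\le t_k-\delta$. Put $I_k:=(t_l,t_k]$ and $\lambda_{ki}:=\int_{I_k}\kappa_i$. The length of $I_k$ is at most $2\delta$, and $\lambda_{ki}=0$ for $i\le l$. For random variables $Y_{ki}$ define
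\begin{equation}\label{avg}
\M[Y_{ki}]:=\sum_{k<\nu:\ t_k\ge\delta}\frac{h_{k+1}}{\delta}\sum_{i=l(k)+1}^{k}\lambda_{ki}\,\EE Y_{ki}.
\end{equation}
This is an integral with respect to a measure of mass at most $2T$. Lemma \ref{lin} below shows that, for each fixed $\eps>0$ and for either family of kernels,
\begin{equation}\label{LI}
\Lim\M\big[\|L_{ki}-I\|^2\big]=0,
\end{equation}
where $I$ is the inclusion of $V$ in $E$.

\medskip
\emph{Step 3. The cost of the dilation.}
Let $x$ and $x'$ be two schemes of the form \eqref{dil}, each with either family of kernels, and with parameters $\eps_1,\eps_2\le\eps$. Put $Z_k:=x_k-x_k'$ and $\eta_k:=\xi_k-\xi_k'$. Both schemes use the same nonexpansive maps, so
\[
\|Z_k\|\le\|Z_{k-1}+B\eta_k+q_k\|,\qquad q_k:=(e^{\eps_1\vartheta_k}-1)x_{k-1}-(e^{\eps_2\vartheta_k'}-1)x'_{k-1}.
\]
By \eqref{mom}, $\EE\|q_k\|^2\le C\eps^2h_k$. By \eqref{ibp} and \eqref{der},
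\[
\big|\EE\big[\langle j(Z_{k-1}+B\eta_k),x_{k-1}\rangle\,\vartheta_k\big]\big|\le Ch_k ,
\]
and the same holds with $x'_{k-1}$ and $\vartheta'_k$. Expanding the exponentials to first order and using \eqref{taylor}, we obtain
\begin{equation}\label{cost}
\EE N(Z_k)\le\EE N(Z_{k-1}+B\eta_k)+C\eps h_k ,
\end{equation}
with $C$ independent of $\eps$. If the two schemes use the same kernels, then $\eta_k=0$. So the dilation changes each of our schemes by at most $C\sqrt\eps$ in $L^2(\Omega)$, at every time.

\medskip
\emph{Step 4. Comparison at a fixed time.}
Now let $x$ and $x'$ have kernels $\kappa^0$ and $\kappa^\delta$ and the same $\eps>0$. Primes refer to the second scheme. Fix $k<\nu$ and put
\[
g:=\kappa_{k+1}^0-\kappa_{k+1}^\delta,\qquad\eta:=\eta_{k+1}=w(g),\qquad\sigma:=\|g\|_{L^2},\qquad\bar Z:=Z_k+\tfrac12B\eta .
\]
Let $\hat Z$ be the average of $\bar Z$ over the standard Gaussian vector $\eta/\sigma$, with all Gaussian coordinates orthogonal to it frozen. Then $\hat Z$ is independent of $\eta$. By symmetry,
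\[
\EE\big[N(\hat Z+\tfrac12B\eta)-N(\hat Z-\tfrac12B\eta)\big]=0 .
\]
The function $z\mapsto N(z+\frac12B\eta)-N(z-\frac12B\eta)$ is $K\|B\eta\|$-Lipschitz. The derivative with respect to the $a$-th coordinate of $\eta/\sigma$ is $\sigma^{-1}\partial_{ge_a}$, where $e_a$ stands for $(0,e_a)$. Therefore \eqref{pis} gives
\begin{equation}\label{sym}
\EE\big[N(Z_k+B\eta)-N(Z_k)\big]\le K|B|\,\sigma\,\|\bar Z-\hat Z\|_{L^2}\le C\sum_a\|\partial_{ge_a}\bar Z\|_{L^2}.
\end{equation}
By the definition of $L_{ki}$,
\begin{equation}\label{dZ}
\partial_{ge_a}\bar Z=\sum_{i\le k}\big[(g,\kappa_i^0)L_{ki}-(g,\kappa_i^\delta)L'_{ki}\big]Be_a+\tfrac12\sigma^2Be_a .
\end{equation}
Since $|g|\le1$ and $\|g\|_{L^1}\le2h_{k+1}$, this is bounded by $\Theta h_{k+1}$. So the indices with $t_k<\delta$ contribute at most $C\delta$ in total to \eqref{sym}.

Let $t_k\ge\delta$, and put $b_t(s):=(c_0-c_\delta)(t-s)$. Then
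\[
g=b_{t_{k+1}}-b_{t_k},\qquad\sum_{i\le k}(\kappa_i^0-\kappa_i^\delta)=b_{t_k}-b_0 .
\]
The functions $g$ and $b_0$ have essentially disjoint supports, and $\|b_t\|_{L^2}$ does not depend on $t$. Hence
\begin{equation}\label{cancel}
\sum_{i\le k}(g,\kappa_i^0-\kappa_i^\delta)+\tfrac12\sigma^2=\tfrac12\big(\|b_{t_{k+1}}\|_{L^2}^2-\|b_{t_k}\|_{L^2}^2\big)=0 .
\end{equation}
Subtracting $Be_a$ times \eqref{cancel} from \eqref{dZ} yields
\[
\partial_{ge_a}\bar Z=\sum_{i\le k}\big[(g,\kappa_i^0)(L_{ki}-I)-(g,\kappa_i^\delta)(L'_{ki}-I)\big]Be_a .
\]
For $i\le k$ the kernels vanish after $t_k$. Before $t_k$ we have $|g|=\kappa^\delta_{k+1}\le\delta^{-1}h_{k+1}\mathbf 1_{I_k}$ almost everywhere, by \eqref{supp}. So the coefficients in the last sum are bounded by the weights in \eqref{avg}. Summing \eqref{cost} and \eqref{sym} over $k$ and using the Cauchy--Schwarz inequality, we get
\[
\max_k\EE N(Z_k)\le C\Big(\eps+\delta+\M\big[\|L_{ki}-I\|^2\big]^{1/2}+\M'\big[\|L'_{ki}-I\|^2\big]^{1/2}\Big).
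\]
By \eqref{LI}, $\Lim\max_k\EE N(Z_k)\le C\eps$. We remove the dilation by Step 3 and let $\eps\to0$. For the schemes of the theorem this gives
\begin{equation}\label{fixed}
\Lim\max_k\EE\|x_k-x_k'\|^2=0 .
\end{equation}

\medskip
\emph{Step 5. The supremum in time.}
Now $\eps=0$. Fix $\tau\in(0,1)$ and let $\delta\le\tau$. Cut $[0,T]$ at points of $\pi$ into at most $1+T/\tau$ intervals of length at most $2\tau$. On such an interval $[t_l,t_r]$, introduce the moving centres
\[
\hat x_k:=S_k\cdots S_{l+1}x_l,\qquad\hat x_k':=S_k\cdots S_{l+1}x_l' .
\]
Then $\|\hat x_k-\hat x'_k\|\le\|x_l-x'_l\|$. The increments of the first scheme after $t_l$ are independent of $x_l$. So Lemma \ref{gauss} bounds the $L^4$ norm of $\max_{l\le k\le r}\|x_k-\hat x_k\|$ by $C\sqrt\tau$.

In the second scheme, delete the increments with $t_l\le t_{k-1}<t_l+\delta$. By \eqref{supp}, this costs at most $C\sqrt\delta$ in $L^4$. The remaining increments are independent of $x_l'$, so the same bound holds. Consequently,
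\[
\EE\max_k\|x_k-x_k'\|\le(1+T/\tau)\max_k\EE\|x_k-x'_k\|+C(1+T/\tau)^{1/4}\sqrt\tau .
\]
Apply \eqref{fixed} and then let $\tau\to0$.
\end{proof}

We now supply the estimate \eqref{LI}, whose proof uses only Steps 1 and 2 above.

\begin{lemma}\label{lin}
Consider the scheme \eqref{dil} with a fixed $\eps>0$ and either family of kernels. Then \eqref{LI} holds.
\end{lemma}

\begin{proof}
For $z\in\D\cap V$, choose $v=(1/\eps,v')$ with $Bv'=-z$, and put $p^z_{ki}:=\partial_ix_k[v]$. This is the response of $x_k$ to an infinitesimal dilation about $z$ at step $i$. By linearity and \eqref{der},
\begin{equation}\label{pz}
p^z_{ki}=p^0_{ki}-L_{ki}z,\qquad\|p^0_{ki}\|\le\Theta .
\end{equation}
The main task is to prove that
\begin{equation}\label{claim}
\Lim\M\big[\Gamma(p^z_{ki},\,x_k-z)\big]=0 .
\end{equation}
Fix $\rho\in(0,1)$. By \eqref{slow}, there is $\tilde z$ with $\|\tilde z-z\|\le\rho$ and $\|S_k\tilde z-\tilde z\|\le M_\rho h_k$. In Steps 1--3 the constants, and the moments of $\Theta$, may depend on $z$ and $\eps$. Only the constants $C_\rho$ depend on $\rho$.

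\medskip
\emph{Step 1. The total dissipation is bounded.}
Put $y_i:=x_i-\tilde z$. Define a random linear form $u_i$ on $\R\times\R^m$ and a remainder $a_i$ by
\[
u_i[(r^0,r')]:=\langle j(y_{i-1}),\eps r^0x_{i-1}+Br'\rangle,\qquad
a_i:=N(y_i)-N(y_{i-1})-u_i[(\vartheta_i,\xi_i)] .
\]
Since $S_i$ is nonexpansive,
\[
\|y_i\|\le\|y_{i-1}+(e^{\eps\vartheta_i}-1)x_{i-1}+B\xi_i\|+M_\rho h_i .
\]
By \eqref{taylor} and \eqref{mom}, it follows that $\EE a_i^+\le C_\rho h_i$. By \eqref{ibp} and \eqref{der}, $|\EE u_i[(\vartheta_i,\xi_i)]|\le Ch_i$. Hence $\sum_i\EE a_i\ge-N(y_0)-CT$. Writing $|a_i|=2a_i^+-a_i$, we obtain
\begin{equation}\label{diss}
\EE N(y_i)\le\EE N(y_{i-1})+C_\rho h_i,\qquad\sum_{i=1}^{\nu}\EE|a_i|\le C_\rho .
\end{equation}

\medskip
\emph{Step 2. A lower bound for $\langle j(y_k),p^z_{ki}\rangle$.}
Fix a window $I_k=(t_l,t_k]$. Let $G_k$ be the increment of $v\cdot(\beta,w)$ over $I_k$, and put $\Sigma_k:=\sum_{i=l+1}^ka_i$. Since $y_l$ is independent of $G_k$, \eqref{ibp} gives
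\begin{equation}\label{win}
\sum_{i=l+1}^k\lambda_{ki}\,\EE\langle j(y_k),p^z_{ki}\rangle=\EE[N(y_k)G_k]
=\sum_{i=l+1}^k\EE\big[u_i[(\vartheta_i,\xi_i)]\,G_k\big]+\EE[\Sigma_kG_k].
\end{equation}
Write $\partial$ for $\partial_{\kappa v}$ with $\kappa=\mathbf 1_{I_k}$. Using \eqref{ibp} once more,
\[
\EE\big[u_i[(\vartheta_i,\xi_i)]\,G_k\big]=\lambda_{ki}\,\EE u_i[v]+\EE\big[(\partial u_i)[(\vartheta_i,\xi_i)]\big].
\]
In the first term,
\[
u_i[v]=\langle j(y_{i-1}),x_{i-1}-z\rangle\ge2N(y_{i-1})-\rho\Theta .
\]
In the second term, $|\partial u_i|\le\Theta\delta$ by \eqref{der}. For the kernels $\kappa^0$ this term vanishes, because $\partial u_i$ is independent of $(\vartheta_i,\xi_i)$. For the kernels $\kappa^\delta$ it is at most $Ch_i\sqrt\delta$ in absolute value, by \eqref{supp}. So its sum over the window is $O(\delta^{3/2})$.

Next, $\sum_{i=l+1}^ku_i[(\vartheta_i,\xi_i)]$ is bounded in $L^2$. This follows from orthogonality for $\kappa^0$ and from \eqref{supp} for $\kappa^\delta$. Hence $\|\Sigma_k\|_{L^2}\le C$. The variable $G_k$ is Gaussian with variance at most $C\delta$. Splitting according to whether $|G_k|\le\delta^{1/3}$, we find
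\[
\EE|\Sigma_kG_k|\le\delta^{1/3}\sum_{i=l+1}^k\EE|a_i|+C\delta^2 .
\]
An index $i$ belongs to the $k$-th window only if $t_i\le t_k<t_i+\delta$. The weights $h_{k+1}/\delta$ of these windows sum to at most $2$. Multiplying \eqref{win} by $h_{k+1}/\delta$, summing over $k$ and using \eqref{diss}, we conclude that
\begin{equation}\label{low}
\M\big[\langle j(y_k),p^z_{ki}\rangle\big]\ge2\,\M[N(y_{i-1})]-C\rho-C_\rho\delta^{1/3}.
\end{equation}

\medskip
\emph{Step 3. Proof of \eqref{claim}.}
Let $l<i\le k$. The Gaussian variables $\vartheta_i$ and $\log(\Lambda_k/\Lambda_i)$ have variance at most $2\delta$. So \eqref{der} gives
\[
\|p^z_{ki}\|\le\frac{\Lambda_k}{\Lambda_i}\|e^{\eps\vartheta_i}x_{i-1}-z\|\le\|y_{i-1}\|+\rho+\Theta\sqrt\delta .
\]
Together with \eqref{diss}, this yields
\[
\EE N(p^z_{ki})+\EE N(y_k)\le2\,\EE N(y_{i-1})+C\rho+C_\rho\sqrt\delta .
\]
Subtracting \eqref{low}, we obtain $\M[\Gamma(p^z_{ki},y_k)]\le C\rho+C_\rho\delta^{1/3}$. Replacing $y_k$ by $x_k-z$ costs at most $C\rho$. Since $\rho$ is arbitrary, \eqref{claim} follows.

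\medskip
\emph{Step 4. From dilations to translations.}
The measures in \eqref{avg} have bounded mass, and all our variables have bounded moments. So convergence to zero in measure implies convergence to zero in mean square.

Suppose first that $D(A)$ is not dense. Then $E$ is uniformly convex, and \eqref{claim} and Lemma \ref{breg} give
\[
\Lim\M\big[\|p^z_{ki}-(x_k-z)\|^2\big]=0,\qquad z\in\D\cap V .
\]
Use this for $z$ and for $0$. By \eqref{pz}, $\Lim\M[\|L_{ki}z-z\|^2]=0$ for every $z\in\mathcal E\cap V$.

Suppose now that $D(A)$ is dense, and let $e\in\mathcal E\cap V$. Apply \eqref{claim} to $z=-Re$ with $R\ge1$. By \eqref{pz} and homogeneity,
\[
\Lim\M\big[\Gamma\big(L_{ki}e+p^0_{ki}/R,\ e+x_k/R\big)\big]=0 .
\]
Hence $\Lim\M[\Gamma(L_{ki}e,e)]\le C/R$, with $C$ independent of $R$. Let $R\to\infty$. Since $e$ is strongly exposed, Lemma \ref{breg} gives $\Lim\M[\|L_{ki}e-e\|^2]=0$.

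In both cases $\mathcal E\cap V$ spans the finite-dimensional space $V$, which proves \eqref{LI}.
\end{proof}

\section{Mild solutions: existence and uniqueness}

We call $(A_n,\pi_n)$ an \emph{admissible approximation} if $|\pi_n|\to0$ and one of the following holds:
\begin{itemize}
\item $A_n=A$ for all $n$;
\item $A_n\to A$ and the affine hull of $D(A)$ is dense.
\end{itemize}
Convergence of processes is understood in the norm $(\EE\sup_{t\le T}\|\cdot\|^2)^{1/2}$, unless stated otherwise.

\begin{theorem}\label{conv}
Let $(\zeta,f,g)$ be data with $\zeta\in\D$ almost surely. For every admissible approximation, the $(A_n,\pi_n)$-schemes with these data converge to a continuous adapted $\D$-valued process $\mathcal S(\zeta,f,g)$. The limit does not depend on the approximation, and two such limits satisfy \eqref{maxest}.
\end{theorem}

\begin{proof}
Two admissible approximations can be interlaced, and \eqref{maxest} passes to the limit. So we need only prove convergence to a continuous $\D$-valued process.

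\medskip
\emph{Step 1. Reduction to the affine hull.}
If the affine hull of $D(A)$ is not dense, then $E$ is uniformly convex and $A_n=A$. Take $Y$ and $P$ from Lemma \ref{proj}. The operator $A\cap(Y\times Y)$ is $m$-accretive in $Y$, with resolvents $J_\lambda|_Y$ and domain $J_1(Y)=D(A)$. Its scheme with data $(\zeta,Pf,Pg)$ is the original scheme. We may thus assume that the affine hull is dense.

\medskip
\emph{Step 2. Constant coefficients.}
Let $w$ consist of $m$ coordinates of $W$, and extend it to negative times on a larger probability space. Let $b\in E$, $B:\R^m\to E$, and $s_n\in\pi_n$ with $s_n\to s$. Let $X^n$ be the scheme started from $x\in\D$ at time $s_n$, with increments
\[
h_kb+B(w_{t_k}-w_{t_{k-1}}).
\]
We absorb $b$ by passing to the operators $A_n-b$. Let $X^{n,\delta}$ be the scheme with mollified increments, as in Theorem \ref{key}.

For fixed $\delta$, Lemma \ref{det} applies to each path. It shows that $X^{n,\delta}$ converges uniformly to a continuous $\D$-valued process $u^\delta$. Theorem \ref{key}, applied after a time shift by $s_n$, gives $\Lim\EE\sup\|X^n-X^{n,\delta}\|=0$. Hence $(X^n)$ is Cauchy in probability for the uniform norm. Its limit is also the limit of $u^\delta$ as $\delta\to0$, so it is continuous and $\D$-valued.

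The same conclusion holds for random initial points that converge in probability to a $\D$-valued variable. Indeed, that variable can be approximated by one with finitely many values, and the scheme is a nonexpansive function of its initial point, path by path.

\medskip
\emph{Step 3. Deterministic step functions.}
Let $\zeta$ be deterministic. Let $f$ and $g$ be deterministic step functions, where $g$ involves only finitely many coordinates of $W$. Move each jump time to the next point of $\pi_n$. By Lemma \ref{mart}, the effect on the scheme tends to zero. Applying Step 2 on the successive intervals gives uniform convergence in probability. By Lemma \ref{gauss} and \eqref{slow}, the suprema of the modified schemes are bounded in $L^4$. So the convergence holds in mean square.

\medskip
\emph{Step 4. General data.}
By Lemma \ref{mart} and density, it suffices to treat elementary data. These take only finitely many values, each of which is a triple as in Step 3. On the event where a given triple occurs, the scheme coincides with the scheme of that triple. The result follows from Step 3.
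\end{proof}

\begin{assumption}\label{A2}
The maps $F:[0,T]\times\Omega\times E\to E$ and $G:[0,T]\times\Omega\times E\to\gamma(\Xi,E)$ are progressively measurable. They are Lipschitz in the last variable, uniformly in $(t,\omega)$. The processes $F(\cdot,0)$ and $G(\cdot,0)$ are square integrable, and $\zeta\in L^2(\Omega,\mathcal F_0;E)$ takes values in $\D$.
\end{assumption}

\begin{definition}\label{mild}
A \emph{mild solution} of \eqref{see} is a continuous adapted process $X$ with $\EE\sup_{t\le T}\|X(t)\|^2<\infty$ and the following property. Along some sequence of partitions with $|\pi_n|\to0$, the $(A,\pi_n)$-schemes with data $(\zeta,F(\cdot,X),G(\cdot,X))$ converge to $X$ uniformly in probability.
\end{definition}

\begin{theorem}[Stochastic Crandall--Liggett theorem]\label{main}
Under Assumptions \ref{A1} and \ref{A2}, equation \eqref{see} has a unique mild solution $X$. The Euler schemes \eqref{euler} converge to $X$ along every admissible approximation, also when they start from $\mathcal F_0$-measurable $\zeta_n\to\zeta$ in $L^2$. If $\tilde X$ is the mild solution starting from $\tilde\zeta$, then
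\[
\EE\sup_{t\le T}\|X(t)-\tilde X(t)\|^2\le C\,\EE\|\zeta-\tilde\zeta\|^2 ,
\]
where $C$ depends only on $K$, $T$ and the Lipschitz constants of $F$ and $G$.
\end{theorem}

\begin{proof}
By Theorem \ref{conv}, the mild solutions are exactly the fixed points of
\[
X\mapsto\mathcal S\big(\zeta,F(\cdot,X),G(\cdot,X)\big).
\]
By \eqref{maxest}, some iterate of this map is a strict contraction on the space of continuous adapted processes with square integrable supremum. This gives existence and uniqueness. The stated bound follows from \eqref{maxest} and Gronwall's lemma.

Let $X^n$ be the Euler scheme. It is the $(A_n,\pi_n)$-scheme with data $(\zeta_n,F(\cdot,X^n),G(\cdot,X^n))$. Let $\bar X^n$ be the $(A_n,\pi_n)$-scheme with data $(\zeta,F(\cdot,X),G(\cdot,X))$. Lemma \ref{mart} gives
\[
\EE\sup_{s\le t}\|X^n-X\|^2\le2\,\EE\sup_{s\le T}\|\bar X^n-X\|^2+C\,\EE\|\zeta_n-\zeta\|^2+C\int_0^t\EE\|X^n-X\|^2\,ds .
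\]
The first term on the right tends to zero by Theorem \ref{conv}. Gronwall's lemma finishes the proof.
\end{proof}

\section{Mild solutions: consistency and stability}

Assumption \ref{A2} holds throughout this section.

\begin{theorem}\label{cons}
Let $X$ be continuous and adapted, with $\EE\sup_{t\le T}\|X(t)\|^2<\infty$. Suppose that
\[
X(t)+\int_0^t\chi\,ds=\zeta+\int_0^tF(s,X)\,ds+\int_0^tG(s,X)\,dW,\qquad t\le T,
\]
where $\chi\in L^1(\Omega\times[0,T];E)$ and $\chi(t)\in AX(t)$ for almost every $(\omega,t)$. Then $X$ is the mild solution.
\end{theorem}

\begin{proof}
Translations are continuous in $L^1$. Averaging over shifts of a uniform grid therefore produces partitions with $|\pi_n|\to0$ such that $\chi(t_k)\in AX(t_k)$ almost surely for $0<k<\nu$, and
\[
\sum_{0<k<\nu}\EE\|r_k\|\to0,\qquad r_k:=\int_{t_{k-1}}^{t_k}\big(\chi(t_k)-\chi(s)\big)\,ds .
\]
Let $\Delta_k$ be the increments for the data $(\zeta,F(\cdot,X),G(\cdot,X))$. Then
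\[
X(t_k)=J_{h_k}\big(X(t_{k-1})+\Delta_k+r_k\big),\qquad0<k<\nu .
\]
So at these points $X$ differs from the scheme by at most $\sum\|r_k\|$. By Theorem \ref{conv} and continuity, $X=\mathcal S(\zeta,F(\cdot,X),G(\cdot,X))$.
\end{proof}

\begin{theorem}\label{stab}
Suppose that the affine hull of $D(A)$ is dense. Let $A_n\to A$, where each $A_n$ satisfies Assumption \ref{A1}. Let $\zeta_n\in\overline{D(A_n)}$ be $\mathcal F_0$-measurable, with $\zeta_n\to\zeta$ in $L^2$. Then the mild solutions for $(A_n,\zeta_n)$ converge to the mild solution for $(A,\zeta)$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, there is $\pi_n$ with $|\pi_n|\le1/n$ whose Euler scheme lies within $1/n$ of the $n$-th mild solution. The approximation $(A_n,\pi_n)$ is admissible, so Theorem \ref{main} applies again.
\end{proof}

\begin{remark}
The Yosida approximations $A_\lambda:=(I-J_\lambda)/\lambda$ are Lipschitz and $m$-accretive, and $A_\lambda\to A$ as $\lambda\to0$. Suppose that the affine hull of $D(A)$ is dense. By Theorems \ref{cons} and \ref{stab}, the solutions of the classical It\^o equations with $A_\lambda$ in place of $A$ converge to the mild solution. If $-A$ generates a linear contraction semigroup, we can pass to the limit in the variation of constants formula for $A_\lambda$. Definition \ref{mild} then gives the usual mild solution.
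\end{remark}

\begin{example}[Nonlinear diffusion]\rm
Let $\mathcal O\subset\R^d$ be a bounded domain. Let $A$ be $m$-completely accretive in $L^2(\mathcal O)$ in the sense of B\'enilan and Crandall \cite{BC}, with $0\in A0$. The Dirichlet $q$-Laplacian, $1<q<\infty$, is an example, with or without the constraint $u\ge0$. The resolvents fix $0$ and are nonexpansive in every $L^p$ norm. So the part of $A$ in $L^p(\mathcal O)$ is $m$-accretive. For $2\le p<\infty$, Theorem \ref{main} gives a solution with continuous paths in $L^p(\mathcal O)$ of
\[
du+Au\,dt\ni\sum_ig_i(u)\,dW^i,\qquad\text{provided that}\quad\sum_i\big(g_i(0)^2+\operatorname{Lip}(g_i)^2\big)<\infty .
\]
\end{example}

\begin{example}[Transport with nonlinear feedback]\rm
Let $2\le p<\infty$, and let $\mathcal R:\ell^p\to\ell^p$ be any nonexpansive map. On $E=L^p(0,1;\ell^p)$ define
\[
Au:=u',\qquad D(A):=\{u\in W^{1,p}(0,1;\ell^p):u(0)=\mathcal R(u(1))\}.
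\]
This describes transport on an infinite network with a nonlinear coupling at the nodes. If $y$ is the difference of two elements of $D(A)$, then
\[
p\int_0^1\sum_i|y_i|^{p-2}y_i\,y_i'=\|y(1)\|_{\ell^p}^p-\|y(0)\|_{\ell^p}^p\ge0 .
\]
So $A$ is accretive. The resolvent equation reduces to $u(0)=\mathcal R(e^{-1/\lambda}u(0)+c)$ for some $c\in\ell^p$, which is solved by the contraction principle. Hence Theorem \ref{main} applies. Here the domain is not affine in general, the flow has no smoothing effect, and $\mathcal R$ need not act on $\ell^2$.
\end{example}

\section{Necessity of $2$-smoothness}

In this section $E$ is an arbitrary real Banach space and $w$ is a real Brownian motion. For Lipschitz $A$, the equation below is solved path by path.

\begin{theorem}\label{nec}
Suppose that there is a constant $C$ with the following property. For every Lipschitz $m$-accretive $A:E\to E$ with $A0=0$, and all unit vectors $u$ and $e$, the solution of
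\[
dX+AX\,dt=e\,dw,\qquad X(0)=u,
\]
satisfies $\EE\|X(1)\|\le C$. Then $E$ is $2$-smooth.
\end{theorem}

The hypothesis is a special case of the estimate \eqref{maxest}, in which the second solution is zero.

\begin{proof}
Suppose that $E$ is not $2$-smooth, and fix $R\ge1$. We claim that there are unit vectors $u$ and $e$, a norming functional $u^*$ of $u$ with $\langle u^*,e\rangle=0$, and $\tau>0$ such that
\begin{equation}\label{corner}
\varphi(\tau)\ge R^2\tau^2,\qquad\text{where }\varphi(s):=\|u+se\|-1 .
\end{equation}
Suppose not. Let $\|u\|=1$ and $\|y\|\le\frac12$, and write $y=\alpha u+y'$ with $\langle u^*,y'\rangle=0$. Then $|\alpha|\le\|y\|$ and $\|y'\|\le2\|y\|$, so
\[
\|u+y\|=(1+\alpha)\Big\|u+\frac{y'}{1+\alpha}\Big\|\le1+\alpha+8R^2\|y\|^2 .
\]
Adding the same bound for $-y$ shows that $E$ is $2$-smooth, the case $\|y\|>\frac12$ being trivial. This proves the claim.

The function $\varphi$ is convex and nonnegative, with $\varphi(0)=0$ and $\varphi(\tau)\le\tau$. So $\mu:=(R\tau)^{-2}\ge1$. The map $x\mapsto\|x\|u$ is nonexpansive, and therefore
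\[
Ax:=\mu\,(x-\|x\|u)
\]
is Lipschitz and $m$-accretive, with $A0=0$. The solution has the form $X=ru+se$, where
\[
ds=-\mu s\,dt+dw,\quad s(0)=0,\qquad\dot r=\mu(\|X\|-r),\quad r(0)=1 .
\]
Since $\|X\|\ge\langle u^*,X\rangle=r$, the function $r$ is nondecreasing. If $r\le R$ and $s\ge R\tau=\mu^{-1/2}$, then convexity and \eqref{corner} give
\[
\dot r=\mu r\,\varphi(s/r)\ge\mu s\,\varphi(\tau)/\tau\ge\mu R^3\tau^2=R .
\]
Hence $r(1)\ge R\ell$, where $\ell$ is the measure of the set $\{t\le1:s(t)\ge\mu^{-1/2}\}$. For $t\ge\frac12$, the Gaussian variable $s(t)$ has variance at least $1/(4\mu)$. So $\EE\ell\ge c_*$ for an absolute constant $c_*>0$. Thus $\EE\|X(1)\|\ge c_*R$, which contradicts the hypothesis when $R$ is large.
\end{proof}

\end{document}
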